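\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[Liouville equation in all dimensions]{Growth and symmetry of solutions to Liouville equation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of
$$-\Delta u=e^{2u}\quad\mbox{in}\quad\R^n,\qquad n\ge2,$$
for which $k(u):=\limsup_{x\to\infty}u(x)/\log|x|<\infty$. For $n=2$ they were described by Eremenko, Gui, Li and Xu by means of Nevanlinna theory. We prove that in every dimension there are only three possibilities. First, $|u|=O(\log|x|)$. Second, $u$ is symmetric about a hyperplane, strictly decreasing away from it, and decays linearly. Third, the spherical means of $-u$ have an order of growth $\rho$ with $3/2\le\rho\le k(u)+1$, and all blow-down limits are homogeneous of degree $\rho$. In particular, if $k(u)<1/2$, then either $|u|=O(\log|x|)$ or $u$ has a hyperplane of symmetry.
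\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivating questions}
We consider classical solutions to
\begin{equation}\label{eq}
-\Delta u=e^{2u}\quad\mbox{in }\R^n,\qquad n\ge2,
\end{equation}
in the class
$$N:=\Big\{u:\ k(u):=\limsup_{x\to\infty}\frac{u(x)}{\log|x|}<\infty\Big\}.$$
The equation and the number $k(u)$ are preserved by the transformations
\begin{equation}\label{tr}
u\mapsto u(\lambda Ox+x_0)+\log\lambda,\qquad \lambda>0,\quad O\in O(n),\quad x_0\in\R^n.
\end{equation}

For $n=2$, Eremenko, Gui, Li and Xu \cite[Theorems 1.6 and 1.9]{EGLX} proved that either $k(u)=-2$, or $2k(u)$ is a non-negative integer and $-u$ has order of growth $k(u)+1$. Up to \eqref{tr}, the planar solutions with $k(u)<1/2$ are
\begin{equation}\label{list}
\log\frac{2}{1+|x|^2}\qquad\mbox{and}\qquad-\log\big(\sqrt{1+t^2}\cosh x_2+t\cos x_1\big),\quad t\ge0,
\end{equation}
and these are exactly the solutions bounded from above. Thus no order of growth lies in $(0,1)$ or in $(1,3/2)$, and every solution of order $1$ is symmetric about a line. This suggests two questions.

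\begin{question}\label{q1}
Does every solution in $N$ have an order of growth when $n\ge3$? Are the two gaps still present?
\end{question}
\begin{question}\label{q2}
Must a solution in $N$ of order $1$ be symmetric about a hyperplane?
\end{question}

The proofs in \cite{EGLX} rest on the developing map, which is not available for $n\ge3$. Cai, Lai and Zhang \cite{CLZ} obtained \eqref{list} again from an area growth estimate, but their argument uses that $u_{zz}-u_z^2$ is holomorphic. The concavity and diameter conjectures of \cite{EGLX} were proved by Bergweiler, Eremenko and Langley \cite{BEL}. In higher dimensions, Gui, Li, Wang and Xu \cite{GLWX} have shown that concave solutions are one-dimensional, and stable or finite Morse index solutions are studied in \cite{Farina,DF}. These hypotheses exclude the second family in \eqref{list} when $t>0$.

We answer Questions \ref{q1} and \ref{q2} affirmatively, in every dimension and for the whole class $N$.

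\subsection{Main results}
Write $x=(x',x_n)$, and let $\langle\cdot\rangle_r$ denote the mean over $\partial B_r$. We measure growth by
$$T(r):=u(0)-\langle u\rangle_r=\int_0^r m(s)\frac{ds}{s},\qquad m(r):=\frac{r^{2-n}}{|\mathbb S^{n-1}|}\int_{B_r}e^{2u}.$$
For $n=2$ this is twice the Nevanlinna characteristic of the developing map, in the Ahlfors--Shimizu form. We say that $u$ has \emph{order} $\rho>0$ if $T(sr)/T(r)\to s^\rho$ as $r\to\infty$, for every $s>0$. This implies $T(r)=r^{\rho+o(1)}$.

\begin{theorem}\label{main}
Let $n\ge2$, and let $u\in N$ be a solution to \eqref{eq}. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $|u(x)|=O(\log|x|)$ as $x\to\infty$, and
\begin{equation}\label{log}
1\le\liminf_{r\to\infty}\frac{T(r)}{\log r}\le\limsup_{r\to\infty}\frac{T(r)}{\log r}\le 2+\max\{k(u),0\}.
\end{equation}
\item[(ii)] Up to a transformation \eqref{tr},
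$$u(x',x_n)=u(x',-x_n),\qquad \partial_nu<0\quad\mbox{for }x_n>0,$$
and $u(x)=-|x_n|+O(|x|^\gamma)$ as $x\to\infty$, for every $\gamma>0$.
\item[(iii)] $u$ has an order $\rho$, and $3/2\le\rho\le k(u)+1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $u$ be a solution to \eqref{eq} which is bounded from above, or more generally satisfies $k(u)<1/2$. Then either (i) holds and $\int_{B_r}e^{2u}=O(r^{n-2}\log r)$, or (ii) holds and $r^{1-n}\int_{B_r}e^{2u}$ has a finite positive limit. If $n=2$, then $u$ belongs to the list \eqref{list}, up to \eqref{tr}.
\end{corollary}

The next theorem takes the place of the asymptotic formula in \cite[Theorem 1.9]{EGLX}.

\begin{theorem}\label{asym}
Let $u\in N$ be a solution to \eqref{eq} for which (i) fails. Then $u$ has an order $\rho\le k(u)+1$, and $\rho=1$ or $\rho\ge3/2$. Every sequence $R_j\to\infty$ has a subsequence along which
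$$-u(R_jx)/T(R_j)\to V(x)\quad\mbox{locally uniformly and in }H^1_{\rm loc}(\R^n),$$
where $V\ge0$ is non-zero, homogeneous of degree $\rho$ and harmonic in $\{V>0\}$. If $n=2$ or $\rho\le3/2$, then $2\rho$ is an integer and, after a rotation, $V=c\,|\mathrm{Re}\,(x_1+ix_2)^\rho|$.
\end{theorem}

\begin{remark}
Planar solutions, viewed as functions on $\R^n$, realize $\rho=k(u)+1$ for $k(u)=0,\frac12,1,\dots$. So the constants $3/2$ and $1/2$ and the bound $k(u)+1$ are sharp in every dimension. The first solution in \eqref{list} has $T(r)\sim2\log r$, and for $n\ge3$ the radial solutions have $T(r)\sim\log r$. So \eqref{log} is sharp for solutions bounded from above when $n\ge3$. Finally, solutions of type (ii) can depend on all $n$ variables; see Proposition \ref{ex}.
\end{remark}

Let us comment on the proof and its sources. We compare \eqref{eq} with the segregation problems studied by Caffarelli--Lin \cite{CL} and Tavares--Terracini \cite{TT}. Blowing down entire solutions with Almgren's frequency was done for a phase separation system by Berestycki--Terracini--Wang--Wei \cite{BTWW}. For \eqref{eq} the frequency formula has error terms of the wrong sign. We show that they become integrable once a certain quotient crosses a threshold, and that \eqref{log} holds if it never does.

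Our H\"older estimate adapts the argument of Noris--Tavares--Terracini--Verzini \cite{NTTV}. For the limit problem, the gap $(1,3/2)$ is due to Soave--Terracini \cite{ST}; see also \cite{OV}. We include a proof in our setting. Improvement of flatness is a standard scheme; see \cite{Savin}, and \cite{Wang} for phase separation.

The symmetry needs two further steps. We use the stress tensor to locate the plane of symmetry up to $o(1)$, although the error in (ii) may be unbounded. Then, since $u$ may be unbounded from above along this plane, we replace moving planes by moving spheres (cf.\ \cite{LZ}) in thin compact shells of very large radius.

Section 2 establishes the order of growth, and Section 3 studies the limit profiles. Theorem \ref{asym} is proved in Section 4, and Theorem \ref{main} and Corollary \ref{cor} in Section 5. Section 6 contains examples and open problems.

\section{The stress tensor and the order of growth}
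From now on $u\in N$ solves \eqref{eq} and $v=-u$, so that $\Delta v=e^{-2v}$. Fix $K>\max\{k(u),0\}$, and choose $M(r)=K\log r+\mathrm{const}$ such that
$$v+M(r)\ge1\quad\mbox{in }B_r,\qquad r\ge1.$$
Put $h(r)=\langle(v+M(r))^2\rangle_r^{1/2}$. Since $v+M(2r)$ is positive and subharmonic in $B_{2r}$,
\begin{equation}\label{sup}
\sup_{B_r}\,(v+M(2r))\le C\big(T(2r)+v(0)+M(2r)\big).
\end{equation}

\begin{proposition}\label{dich}
Either $\limsup_{r\to\infty}T(r)/\log r\le K+2$, or there is $\rho\in(0,\infty)$ such that $h(sr)/h(r)\to s^\rho$ for all $s>0$ and $h(r)=r^{\rho+o(1)}$.
\end{proposition}

\begin{proof}
Primes denote derivatives in $t=\log r\ge0$. Set
$$\sigma=\langle(x\cdot\nabla v)^2\rangle_r^{1/2},\quad J=\langle(v+M)\,x\cdot\nabla v\rangle_r,\quad E=\frac{r^{2-n}}{|\mathbb S^{n-1}|}\int_{B_r}\big(|\nabla v|^2-e^{-2v}\big),\quad q=\frac Eh.$$
Note that $m=\langle x\cdot\nabla v\rangle_r\le\sigma$. The tensor $\nabla v\otimes\nabla v-\frac12(|\nabla v|^2-e^{-2v})I$ is divergence free. Testing it with $x$ gives the Pohozaev identity
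\begin{equation}\label{poh}
E'=2\sigma^2-2m\ge2\sigma^2-2\sigma.
\end{equation}
Differentiation of $h^2$ and Green's formula give
\begin{equation}\label{green}
hh'=J+K\langle v+M\rangle_r,\qquad J-E=m+\frac{r^{2-n}}{|\mathbb S^{n-1}|}\int_{B_r}(v+M)e^{-2v}\ge0.
\end{equation}
Since $J\le h\sigma$, it follows that
\begin{equation}\label{qs}
q\le\sigma,\qquad q\le h'\le\sigma+K.
\end{equation}

Case 1: $q\le K+2$ for all $t$. Let $s=t^{-1}\int_0^t\sigma$. We integrate \eqref{poh} and \eqref{qs}, and use the Cauchy--Schwarz inequality and $E\le(K+2)h$. This gives
$$2s^2-2s\le(K+2)(s+K)+O(1/t),$$
that is, $(s-K-2)(2s+K)\le O(1/t)$. As $T(e^t)-T(1)\le ts$, the first alternative holds.

Case 2: $q_0:=q(t_0)>K+2$ for some $t_0$. By \eqref{poh} and \eqref{qs}, wherever $q\ge0$ we have
$$hq'=E'-qh'\ge\sigma(\sigma-K-2).$$
Hence $\sigma\ge q\ge q_0$ for $t\ge t_0$, and
$$\frac{q'}q\ge\frac{\sigma-K-2}{h}\ge\beta\frac{h'}h,\qquad\beta=\frac{q_0-K-2}{q_0+K}>0.$$
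Therefore $h'\ge q\ge ch^\beta$, and $\int^\infty dt/h\le C\int^\infty h^{-1-\beta}dh<\infty$.

Consider the frequency $\Phi=E/h^2=q/h$. Since $\sigma\ge q>2$,
$$h^2\Phi'\ge2\sigma^2-2\sigma-2q(\sigma+K)\ge-2(K+1)q.$$
So $(\log\Phi)'\ge-2(K+1)/h$, and $\Phi$ has a limit $\rho\in(0,\infty]$. Moreover $h'/h\ge\Phi$, so $h$ grows at least like a positive power of $r$. On the other hand, $\Delta v\le Cr^{2K}$ in $B_r$ and \eqref{sup} give $h\le Cr^{2K+2}$. Thus $\rho<\infty$.

It remains to show that $h'/h-\Phi$ is integrable. Splitting the integral in \eqref{green} according to whether $v\le t$ or $v>t$, we find $J-E\le C(1+t)(1+m)$. The function $\bar h=\langle v+M\rangle_r$ satisfies $1\le\bar h\le h$ and $\bar h'=m+K$. Since $1+t\le Ch^{1/2}$,
$$0\le\frac{h'}h-\Phi\le\frac{C\bar h'}{\bar h^{3/2}}+\frac Kh,$$
and the right-hand side is integrable.
\end{proof}

\section{Limit profiles and improvement of flatness}
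Fix $\alpha\in(0,1)$. Constants in this section depend only on $n$ and $\alpha$.

A \emph{profile} is a subharmonic function $V\ge0$ of class $C^\alpha_{\rm loc}\cap H^1_{\rm loc}$ which is harmonic in $\{V>0\}$, and for which $\nabla V\otimes\nabla V-\frac12|\nabla V|^2I$ is divergence free. An \emph{approximate profile} is either a smooth solution $V\ge0$ of
$$\Delta V=\varepsilon\Lambda e^{-2V/\varepsilon},\qquad\varepsilon,\Lambda>0,$$
or a profile, in which case we put $\varepsilon=\Lambda=0$. In both cases
$$S=\nabla V\otimes\nabla V-\tfrac12\big(|\nabla V|^2-\varepsilon\Delta V\big)I$$
is divergence free. We set
$$\eta(V)=\varepsilon\log(e+\Lambda),\qquad\delta(V)=\varepsilon(1+\Lambda)^{2\alpha}.$$
Then
\begin{equation}\label{small}
\varepsilon\le\eta\le C\delta,\qquad\eta^{1-\alpha}(\varepsilon\Lambda)^\alpha\le C\delta,\qquad0\le\Delta V\le\varepsilon\ \mbox{ in }\{V>\eta\}.
\end{equation}
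The function $V(x_0+r\,\cdot)/a$ is an approximate profile with parameters $\varepsilon/a$ and $r^2\Lambda$. So for $r\le1$ its $\eta$ and $\delta$ are at most $\eta(V)/a$ and $\delta(V)/a$.

We recall Almgren's formula for a profile $V\not\equiv0$ in $\R^n$; see \cite{CL,TT}. Let
$$H=r^{1-n}\int_{\partial B_r(x)}V^2,\qquad D=r^{2-n}\int_{B_r(x)}|\nabla V|^2,\qquad F(x,r)=D/H.$$
From $V\Delta V=0$ and $\operatorname{div}S=0$ we get $r\partial_rH=2D$ and $\partial_rD=2r^{2-n}\int_{\partial B_r(x)}(\partial_rV)^2$. Consequently $H>0$, $F$ is non-decreasing in $r$, and $F(x,\cdot)\equiv\rho$ if and only if $V$ is homogeneous of degree $\rho$ about $x$. If $V=O(|x|^\rho)$ at infinity, then $F\le\rho$. At a zero of $V$, H\"older continuity gives $\nu(x):=F(x,0+)\ge\alpha$.

\begin{lemma}\label{closed}
Let approximate profiles $V_j$ with $\eta(V_j)\to0$ converge locally uniformly to $V\in C^\alpha_{\rm loc}$. Then they converge in $H^1_{\rm loc}$, and $V$ is a profile.
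\end{lemma}
\begin{proof}
The positive measures $\Delta V_j$ have locally bounded mass. For $w=V_i-V_j$ and a cutoff $\xi$,
$$\int\xi|\nabla w|^2=\frac12\int w^2\Delta\xi-\int\xi w\,\Delta w\to0.$$
So we can pass to the limit in $\operatorname{div}S=0$. By \eqref{small}, $V$ is harmonic where it is positive.
\end{proof}

\begin{lemma}\label{holder}
An approximate profile in $B_2$ satisfies
$$[V]_{C^\alpha(B_{1/2})}\le C\big(\sup_{B_1}V+\delta(V)\big).$$
Hence a locally bounded sequence with $\delta(V_j)\to0$ has a subsequence converging to a profile, locally uniformly and in $H^1_{\rm loc}$.
\end{lemma}
\begin{proof}
We first show that a profile $W$ with $[W]_{C^\alpha(\R^n)}<\infty$ is constant. If it has no zeros, this is Liouville's theorem. Otherwise, if $W\not\equiv0$, then $F(x,\cdot)\equiv\alpha$ at every zero $x$. The zero set is then a cone about each of its points, hence an affine subspace. If its codimension is at least two, it is removable. If it is a hyperplane, we use odd reflection on each side. In both cases Liouville's theorem gives $W\equiv0$.

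Now let $Q$ be the supremum over $x\neq y$ in $B_1$ of $a(d/r)^\alpha$, where
$$a=|V(x)-V(y)|,\qquad r=|x-y|,\qquad d=\min\{1-|x|,1-|y|\}.$$
We may assume $Q>0$. Choose $x,y$ with $Q\le2a(d/r)^\alpha$. We claim that $d\le Cr$ or $a\le C\eta(V)$.

If not, there is a sequence of such configurations with $d/r\to\infty$ and $\eta/a\to0$. The functions $W=V(x+r\,\cdot)/a$ have $C^\alpha$ seminorm at most $4$ in $B_{d/2r}$, and oscillation at least $1$ in $\overline{B_1}$. If $W(0)$ is bounded along a subsequence, Lemma \ref{closed} produces a non-constant profile with finite seminorm. If $W(0)\to\infty$, then by \eqref{small} the functions $W-W(0)$ subconverge to a non-constant harmonic function with finite seminorm. Both are impossible, which proves the claim.

If $d\le Cr$, then $Q\le C\sup_{B_1}V$. Otherwise $\eta>0$, so $V$ is smooth, and the interior gradient estimate gives $a\le C(r/d)(\sup_{B_1}V+\varepsilon\Lambda)$. Thus $Q\le Ca^{1-\alpha}(\sup_{B_1}V+\varepsilon\Lambda)^\alpha$. We conclude by $a\le\sup_{B_1}V$, $a\le C\eta$ and \eqref{small}.
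\end{proof}

At a zero $x_0$ of a profile $V\not\equiv0$ in $\R^n$, the functions $V(x_0+r\,\cdot)/\sqrt H$ therefore subconverge as $r\to0$. The limits are non-zero profiles, homogeneous of degree $\nu(x_0)$. We call them blow-ups.

Suppose that $n\ge2$ and that $V$ itself is homogeneous of degree $\rho>0$. It has a zero $x_0\ne0$, since otherwise it would be harmonic in $\R^n$. At any such zero, $\nu(x_0)\le\rho$. The blow-ups at $x_0$ are constant in the direction $x_0$, because $x\cdot\nabla V=\rho V$, so they are profiles in $\R^{n-1}$. If $\nu(x_0)=\rho$, then also $(x-x_0)\cdot\nabla V=\rho V$, and $V$ itself is a profile in $\R^{n-1}$. We refer to these facts as \emph{dimension reduction}.

\begin{lemma}\label{liou}
If a non-zero profile $V$ in $\R^n$ is homogeneous of degree $\rho>0$, then $\rho\ge1$, with equality only for $V=|b\cdot x|$, $b\in\R^n$. A profile $W$ in $\R^n$ with $\big|W-|x_n|\big|\le1$ equals $|x_n+\tau|$ for some $\tau\in[-1,1]$.
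\end{lemma}
\begin{proof}
For $n=1$ the first statement holds because $|V'|$ is constant. For $n\ge2$ it follows by dimension reduction. The profile $W$ is not constant, so it has a zero $x_0$. There $1\le\nu(x_0)\le F(x_0,r)\le1$. Hence $W=|b\cdot(x-x_0)|$, and necessarily $b=\pm e_n$.
\end{proof}

The next estimate is used both for the improvement of flatness and for the symmetry. Put $\bar x=(x',-x_n)$.

\begin{lemma}\label{odd}
Let $V$ be an approximate profile in $B_1$ with $\big|V-|x_n|\big|\le a$ and $\eta(V)\le a$, where $0<a\le1/100$. Then
\begin{equation}\label{grad}
|\nabla V-\sgn(x_n)e_n|\le Ca/|x_n|\qquad\mbox{in }B_{7/8}\cap\{|x_n|\ge4a\}.
\end{equation}
Moreover, there is a harmonic function $\psi$ in $B_{1/2}$, even in $x_n$, such that $|\psi|\le Ca$ and
\begin{equation}\label{oddest}
|V(x)-V(\bar x)-\psi(x)|\le C\big(a^{3/2}x_n^{-1/2}+\varepsilon x_n^2\big)\qquad\mbox{in }B_{1/4}\cap\{x_n\ge4a\}.
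\end{equation}
\end{lemma}
\begin{proof}
Let $g=V-|x_n|$. By \eqref{small}, $0\le\Delta g\le\varepsilon\le a$ for $|x_n|>2a$, and \eqref{grad} follows. The measure $d\mu=(|\nabla g|^2+\varepsilon\Delta V)dx$ satisfies
\begin{equation}\label{mu}
\mu(B_a(x))\le Ca^n\Big(\frac a{a+|x_n|}\Big)^2,\qquad x\in B_{3/4}.
\end{equation}
For $|x_n|\ge5a$ this follows from \eqref{grad}. For $|x_n|<5a$ we have $0\le V\le8a$ in $B_{2a}(x)$. Subharmonicity then gives $\int_{B_a(x)}|\nabla V|^2\le Ca^n$ and $\int_{B_a(x)}\Delta V\le Ca^{n-1}$.

Let $\chi\in C_c^\infty(B_{3/4})$ be even in $x_n$, and let $X=(-x_n\nabla_{x'}\chi,\chi)$. The symmetric part of $DX$ is bounded by $C(|x_n||D^2\chi|+|\partial_n\chi|)$. Write $S=S_0+S_1+S_2$, where
$$S_0=e_n\otimes e_n-\tfrac12I,\qquad S_1=\sgn(x_n)\big(e_n\otimes\nabla g+\nabla g\otimes e_n-\partial_ng\,I\big),\qquad|S_2|\,dx\le C\,d\mu.$$
With $Y^i=-|x_n|\partial_i\chi$ we have
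$$S_1:DX=\sgn(x_n)\nabla g\cdot\nabla\chi+\sum_{i<n}\big(\partial_ig\,\partial_nY^i-\partial_ng\,\partial_iY^i\big).$$
The sum has integral zero, because $Y^i$ is Lipschitz with compact support. The integral of the first term is $-\frac12\int\omega\Delta\chi$, where
$$\omega(x)=g(x',|x_n|)-g(x',-|x_n|),\qquad|\omega|\le2a.$$
Since $\int S:DX=\int S_0:DX=0$, we obtain
\begin{equation}\label{weak}
\Big|\int\omega\Delta\chi\Big|\le C\int\big(|x_n||D^2\chi|+|\partial_n\chi|\big)\,d\mu.
\end{equation}

Fix $p\in B_{1/4}$ with $p_n\ge4a$. Let $\Gamma$ be the fundamental solution of $\Delta$, and let $\varrho$ be a standard radial mollifier supported in $B_{p_n/2}$. Let $\xi\in C_c^\infty(B_{3/4})$ be radial and equal to $1$ in $B_{2/3}$. We take
$$\chi=\xi G,\qquad G(x)=(\Gamma*\varrho)(x-p)+(\Gamma*\varrho)(x-\bar p).$$
Then $\int\omega\Delta\chi=2(\omega*\varrho)(p)-2\psi(p)$, where
$$\psi(p)=-\frac12\int\omega\,(2\nabla\xi\cdot\nabla G+G\Delta\xi).$$
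On the support of $\nabla\xi$ we have $G=\Gamma(x-p)+\Gamma(x-\bar p)$. With this expression, $\psi$ is defined for all $p\in B_{1/2}$, and it is harmonic, even, and bounded by $Ca$. As $|\Delta\omega|\le\varepsilon$ in $B_{p_n/2}(p)$, we also have $(\omega*\varrho)(p)=V(p)-V(\bar p)+O(\varepsilon p_n^2)$.

Put $d(x)=p_n+|x-(p',0)|$. Then $|D^2\chi|\le Cd^{-n}$ and $|\nabla\chi|\le Cd^{1-n}$. Since $\partial_n\chi=0$ on $\{x_n=0\}$, these bounds give $|\partial_n\chi|\le C|x_n|d^{-n}$. By \eqref{mu} and integration in $x'$, the right-hand side of \eqref{weak} is at most
$$Ca^2\int_0^\infty\frac{dt}{(a+t)(p_n+t)}\le Ca^{3/2}p_n^{-1/2}.$$
This proves \eqref{oddest}.
\end{proof}

\begin{lemma}\label{flat}
There are $\theta\in(0,1/8)$, $a_0>0$ and $C$ with the following property. Let $V$ be an approximate profile in $B_1$ with
$$\big|V-|x_n|\big|\le a\le a_0,\qquad V(0)+\delta(V)\le a_0a.$$
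Then $\big|V-|b\cdot x|\big|\le\theta^{3/2}a$ in $B_\theta$, for some $b$ with $|b-e_n|\le Ca$.
\end{lemma}
\begin{proof}
Consider a sequence $V_j$ with $\big|V_j-|x_n|\big|\le a_j\to0$ and $V_j(0)+\delta(V_j)=o(a_j)$. We show that, along a subsequence,
\begin{equation}\label{lin}
V_j=|x_n+a_j\Psi|+o(a_j)\quad\mbox{uniformly in }B_{1/8},
\end{equation}
where $\Psi$ is harmonic in $B_{1/2}$ and $|\Psi|\le C$. Then $\Psi(0)=0$, and $b_j=e_n+a_j\nabla\Psi(0)$ gives an error at most $(C\theta^2+o(1))a_j$ in $B_\theta$. For small $\theta$ the lemma follows by contradiction.

Let $y_j\in B_{3/4}\cap\{x_n=0\}$ be arbitrary. By Lemmas \ref{holder} and \ref{liou}, along a subsequence,
\begin{equation}\label{micro}
V_j(y_j+a_jx)/a_j\to|x_n+\tau|\quad\mbox{locally uniformly},\qquad|\tau|\le1.
\end{equation}
Hence the functions $f_j=(V_j(x)+V_j(\bar x)-2x_n)/a_j$ tend to zero uniformly on $B_{3/4}\cap\{x_n=2a_j\}$. In $\{x_n>2a_j\}$ they satisfy $|f_j|\le2$ and $\Delta f_j=o(1)$. A barrier gives $|f_j|\le Cx_n+o(1)$ in $B_{1/2}\cap\{x_n\ge2a_j\}$. So, along a subsequence, $f_j-2\Psi_1\to0$ uniformly in $B_{1/4}\cap\{x_n\ge2a_j\}$, where $\Psi_1$ is harmonic in $B_{1/2}$ and odd in $x_n$.

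Let $\psi_j$ be given by Lemma \ref{odd}. We may assume that $\psi_j/a_j\to2\Psi_0$ locally uniformly in $B_{1/2}$. Put $\Psi=\Psi_0+\Psi_1$.

It suffices to check \eqref{lin} along convergent sequences $x_j\in B_{1/8}$. If $|(x_j)_n|/a_j\to\infty$, it follows from \eqref{oddest} and the convergence of $f_j$. If $(x_j)_n/a_j$ is bounded, we use \eqref{micro} with $y_j=(x_j',0)\to y$. Applying \eqref{oddest} at $y_j+ta_je_n$ gives $|2\tau-2\Psi_0(y)|\le Ct^{-1/2}$ for every $t\ge4$. Thus $\tau=\Psi_0(y)=\Psi(y)$, and \eqref{micro} gives \eqref{lin} at $x_j$.
\end{proof}

\begin{corollary}\label{iter}
There is $a_1>0$ with the following property. Let $V$ be an approximate profile in $B_1$ with $\big|V-|x_n|\big|\le a_1$, and put $d=V(0)+\delta(V)$.
\begin{enumerate}
\item[(a)] If $d=0$, then $\big|V-|b\cdot x|\big|\le C|x|^{3/2}$ for some $b$ with $|b-e_n|\le1/2$.
\item[(b)] If $0<d\le a_1$, then $d\,\sup_{B_1}\Delta V\ge c>0$.
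\end{enumerate}
\end{corollary}
\begin{proof}
Put $A_r=a_1r^{3/2}+d/a_0$. The sum of $A_r/r$ over the radii $r=\theta^i\ge d/a_1$, $i\ge0$, is at most $Ca_1$. If $a_1$ is small, we can therefore start with $b_1=e_n$ and apply Lemma \ref{flat} successively to rotations of $V(r\,\cdot)/(r|b_r|)$. For these radii we get
$$\big|V-|b_r\cdot x|\big|\le A_r\ \mbox{ in }B_r,\qquad|b_{\theta r}-b_r|\le CA_r/r,\qquad|b_r-e_n|\le1/2.$$
If $d=0$, this gives (a). If $0<d\le a_1$, the smallest of these radii satisfies $r\le Cd$. For $a_1$ small,
$$cr\le\langle V\rangle_r-V(0)\le r^2\sup_{B_1}\Delta V,$$
which gives (b).
\end{proof}

\begin{proposition}[cf.\ \cite{TT,ST}]\label{gap}
Let $V\not\equiv0$ be a profile in $\R^n$, $n\ge2$, homogeneous of degree $\rho>0$. Then $\rho=1$ or $\rho\ge3/2$. If $n=2$ or $\rho\le3/2$, then $2\rho$ is an integer and $V=c\,|\mathrm{Re}\,(x_1+ix_2)^\rho|$ after a rotation. Moreover, $V$ has a zero $y\ne0$ with $\nu(y)=1$.
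\end{proposition}
\begin{proof}
We first show that near a zero with $\nu=1$ we have $V=|w|$, where $w$ is harmonic and $\nabla w\neq0$. By Lemma \ref{liou}, after translating this zero to the origin, rotating and rescaling, $\big|V-|x_n|\big|\le a_1/2$ in $B_2$. Corollary \ref{iter} applies at every zero $z\in B_1$, and gives
\begin{equation}\label{exp}
V(x)=|b(z)\cdot(x-z)|+O(|x-z|^{3/2}),\qquad|b(z)-e_n|\le1/2.
\end{equation}
Comparing two such expansions yields $|b(z)-b(\tilde z)|\le C|z-\tilde z|^{1/2}$.

Let $x$ be near $0$ with $V(x)>0$, let $z$ be a nearest zero, and let $d=|x-z|$. Then $V$ is harmonic in $B_d(x)$. The hyperplane through $z$ orthogonal to $b(z)$ does not meet $B_{d/2}(x)$. Indeed, at a point of intersection the mean value property and \eqref{exp} would give $cd\le Cd^{3/2}$. Therefore $\nabla V(x)=\pm b(z)+O(d^{1/2})$.

Set $w=V\sgn(\partial_nV)$ in $\{V>0\}$, and $w=0$ elsewhere. Then $w$ is Lipschitz near $0$, and $\nabla w$ extends continuously by $b$ to the zero set, which has measure zero by \eqref{exp}. So $w\in C^1$ and $\partial_nw>0$. Being $C^1$ and harmonic off a $C^1$ hypersurface, $w$ is harmonic.

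If $n=2$, dimension reduction shows that $\nu=1$ at all zeros other than the origin. Hence $V=cr^\rho|\cos\rho(\vartheta-\vartheta_0)|$ in polar coordinates. Periodicity makes $2\rho$ an integer, and $\rho\ge1$ by Lemma \ref{liou}.

For $n\ge3$ we use induction. If $\nu(x_0)>1$ at some zero $x_0\ne0$, then $\rho\ge\nu(x_0)\ge3/2$, and in the case $\rho=3/2$ the function $V$ is a profile in $\R^{n-1}$. Otherwise $V=|w|$ locally in $\R^n\setminus\{0\}$, with $w$ harmonic and unique up to sign. This domain is simply connected, so $w$ is defined globally, and it extends harmonically to the origin. Then $\rho$ is an integer. The case $\rho=1$ is Lemma \ref{liou}.

Finally, by induction a blow-up at a zero $x_0\ne0$ has a zero $z$ with $\nu(z)=1$. It is not harmonic near $z$, so the rescalings of $V$ have zeros tending to $z$. By the monotonicity of $F$ and convergence in $H^1_{\rm loc}$, these zeros eventually have $\nu<3/2$, and hence $\nu=1$.
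\end{proof}

\section{Proof of Theorem \ref{asym}}
\begin{proof}[Proof of Theorem \ref{asym}]
By Jensen's inequality and the monotonicity of $\langle v\rangle_r$, we have $r\partial_r\langle v\rangle_r=m(r)\ge r^2e^{-2\langle v\rangle_r}/n$. So $e^{2\langle v\rangle_r}\ge r^2/n$, and the lower bound in \eqref{log} always holds. If the first alternative of Proposition \ref{dich} held for every $K>\max\{k(u),0\}$, then \eqref{log} and \eqref{sup} would give (i). So we can fix $K$ for which the second alternative holds.

Choose $\alpha\in(0,1)$ with $4\alpha(K+1)<\rho$. For fixed $s_0\ge1$, the function
\begin{equation}\label{VR}
V_R(x)=\frac{v(Rx)+M(s_0R)}{h(R)}
\end{equation}
is an approximate profile in $B_{s_0}$, with $\varepsilon=1/h(R)$ and $\Lambda=R^2e^{2M(s_0R)}$. Thus
\begin{equation}\label{def}
\delta(V_R)\le CR^{4\alpha(K+1)}/h(R)\to0.
\end{equation}
A change of $s_0$ changes $V_R$ by a constant $o(1)$, and $\langle V_R^2\rangle_s\to s^{2\rho}$ for every $s>0$. By subharmonicity the $V_R$ are locally bounded.

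By Lemma \ref{holder}, every sequence $R_j\to\infty$ has a subsequence along which $V_{R_j}$ converges to a profile $V$ in $\R^n$ with $\langle V^2\rangle_s=s^{2\rho}$. Then $F(0,\cdot)\equiv\rho$, so $V$ is homogeneous of degree $\rho$. Also $T(sR_j)/h(R_j)\to s^\rho\langle V\rangle_1>0$. Hence $u$ has order $\rho$. Proposition \ref{gap} now gives all the assertions except $\rho\le k(u)+1$.

Take a zero $y$ of $V$ with $|y|=1$ and $\nu(y)=1$, and let $s_0=2$. By Lemma \ref{liou}, after a rotation there are $s\in(0,1/2)$ and $a>0$ with
$$\big|V(y+sx)/a-|x_n|\big|\le a_1/2\quad\mbox{in }B_1.$$
Since $V$ is not harmonic in any neighborhood of $y$, \eqref{small} provides points $y_j\to y$ with $V_{R_j}(y_j)\le\eta(V_{R_j})$. We apply Corollary \ref{iter}(b) to $V_{R_j}(y_j+s\,\cdot)/a$. For any real $k'>k(u)$, the Laplacian of this function is at most $CR_j^{2k'+2}/h(R_j)$ in $B_1$. Together with \eqref{def} this gives
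$$h(R_j)^2\le CR_j^{2k'+2+4\alpha(K+1)}.$$
So $\rho\le k'+1+2\alpha(K+1)$. We let $\alpha\to0$ and $k'\to k(u)$.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}
We first show that for order one the blow-down is unique, with a nearly bounded error.

\begin{lemma}\label{sheet}
If $\rho=1$ in Theorem \ref{asym}, then there is $b\ne0$ such that $v(x)=|b\cdot x|+O(|x|^\gamma)$ as $x\to\infty$, for every $\gamma\in(0,1)$.
\end{lemma}
\begin{proof}
Let
$$A(r)=\min_{b\in\R^n}\ \sup_{B_r}\big|v+M(r)-|b\cdot x|\big|,$$
and let $b_r$ be a minimizer. All limits of \eqref{VR} have the form $|b\cdot x|$. Hence $A(r)=o(h(r))$, and $r|b_r|$ is comparable to $h(r)=r^{1+o(1)}$.

Choose $\alpha$ with $4\alpha(K+1)<\gamma$. By \eqref{def}, for large $r$ Lemma \ref{flat} applies to a rotation of $(v(r\,\cdot)+M(r))/(r|b_r|)$, with $a=(A(r)+r^\gamma)/(r|b_r|)$. Since $M(r)-M(\theta r)$ is constant, we get
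$$A(\theta r)\le\theta^{3/2}A(r)+r^\gamma$$
for all large $r$. Iteration gives $A(r)\le\theta^{3j/2}A(\theta^{-j}r)+Cr^\gamma$. As $A(r)=O(r^{5/4})$, letting $j\to\infty$ yields $A(r)\le Cr^\gamma$.

It follows that $\big||b_r\cdot x|-|b_{2r}\cdot x|\big|\le Cr^\gamma$ in $B_r$, and so $\min_\pm|b_{2r}\pm b_r|\le Cr^{\gamma-1}$. With a suitable choice of signs, $b_{2^j}=b+O(2^{j(\gamma-1)})$ for some $b$. This is the required expansion, and $b\ne0$ because $h(r)=r^{1+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The three cases give different growth of $T$, so they exclude each other. By Theorem \ref{asym}, it remains to prove (ii) when $\rho=1$. By Lemma \ref{sheet} and \eqref{tr}, we may assume that $v=|x_n|+O(|x|^\gamma)$ for all $\gamma>0$. We now fix $\gamma=1/100$, take $R$ large, and put $L=R^{1/10}$. All terms $o(\cdot)$ below refer to $R\to\infty$ and are uniform.

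\smallskip
\emph{Step 1: centering.} Apply Lemma \ref{odd} to $(v(R\,\cdot)+M(R))/R$, with $a=CR^{\gamma-1}$ and $\varepsilon=1/R$. Define $\tau_R=-R\psi(0)/2=O(R^\gamma)$, and note that $|\nabla\psi|\le Ca$ in $B_{1/4}$. For $|x|\le2R^{3/4}$ we obtain
\begin{align*}
\nabla v(x)&=\sgn(x_n)e_n+O(R^\gamma/L)&&\mbox{if }|x_n|\ge L/4,\\
v(x)-v(\bar x)&=-2\tau_R+O\big(R^{3\gamma/2}L^{-1/2}+R^{\gamma-1/4}\big)&&\mbox{if }x_n\ge L/4.
\end{align*}
Let $U(x)=v(x+\tau_Re_n)+M(R)$ and $Q=\{|x'|\le R^{3/4},\ |x_n|\le20L\}$. In $Q$ we have
\begin{equation}\label{U1}
\Delta U=e^{2M(R)}e^{-2U},\qquad0\le U=|x_n|+o(L).
\end{equation}
Since $R^{2\gamma}/L\to0$, we also have
\begin{equation}\label{U2}
\nabla U=\sgn(x_n)e_n+o(1),\qquad U(x)-U(\bar x)=o(1)\qquad\mbox{in }Q\cap\{|x_n|\ge L/2\}.
\end{equation}

\smallskip
\emph{Step 2: the shells.} Fix $s_*>0$, independent of $R$. For $s_*\le s\le5L$ let $p_s=(R+s)e_n$ and
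$$\Omega_s=\{x:\ R-L<|x-p_s|<R,\quad x_n<10L\}.$$
For $x\in\overline{\Omega_s}$ put
$$y=R-|x-p_s|\in[0,L],\qquad\lambda=\frac R{R-y},\qquad x^s=p_s+\lambda^2(x-p_s),$$
and compare $U$ with its Kelvin transform:
$$W_s(x)=U(x)-\lambda^{n-2}U(x^s).$$

Here $|x'|^2\le20RL$, so the unit vector from $x$ towards $p_s$ is $e_n+O(\sqrt{L/R})$. The point $x^s$ is obtained by moving $x$ a distance $(1+\lambda)y$ in the opposite direction. Let $t=x_n-y$, and note that $t\ge s$. As $L^3/R\to0$, both $x$ and $x^s$ lie in $Q$, and
\begin{equation}\label{geo}
x=(x',t+y),\qquad x^s=(x',t-y)+o(y/L),\qquad W_s(x)=U(x)-U(x^s)+o(y/L).
\end{equation}

Since $W_s=0$ for $y=0$, the quotient $W_s/y$ extends continuously, as the inner normal derivative, to the compact set $\{(s,x):s_*\le s\le5L,\ x\in\overline{\Omega_s}\}$. We claim that for large $R$,
\begin{equation}\label{bd}
W_s/y>0\qquad\mbox{if }s=5L,\mbox{ or }x_n=10L,\mbox{ or }y=L.
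\end{equation}
If $(x^s)_n\ge L/2$, then $W_s/y=2+o(1)$ by \eqref{U2} and \eqref{geo}. This covers $s=5L$ and $x_n=10L$. Let now $y=L$. If $|(x^s)_n|\le L/2$, then $W_s\ge L/2-o(L)$ by \eqref{U1}. If $(x^s)_n\le-L/2$, then $U(x^s)=U(\overline{x^s})+o(1)$ and $x-\overline{x^s}=2te_n+o(1)$. Hence $W_s=(2+o(1))t+o(1)$, which is positive because $t\ge s_*$. This proves \eqref{bd}.

\smallskip
\emph{Step 3: moving the spheres.} We show that $W_s/y>0$ in $\overline{\Omega_s}$ for all $s\in[s_*,5L]$. Otherwise there is a largest $s$ for which this fails. By \eqref{bd}, $s<5L$, and by continuity $W_s\ge0$ in $\Omega_s$. Since $U\ge0$ and $\lambda>1$, this implies $U(x)\ge U(x^s)$. Therefore
$$\Delta W_s=e^{2M(R)}\big(e^{-2U(x)}-\lambda^{n+2}e^{-2U(x^s)}\big)<0\quad\mbox{in }\Omega_s.$$
The strong maximum principle and Hopf's lemma give $W_s/y>0$ in $\Omega_s$ and on $\{y=0,\ x_n<10L\}$. The rest of $\partial\Omega_s$ is covered by \eqref{bd}. This contradicts the choice of $s$.

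\smallskip
\emph{Step 4: the limit.} Let $R\to\infty$ along a sequence for which $\tau_R\to\tau\in[-\infty,\infty]$. Fix a real $t_0>\tau$ and a point $x$ with $x_n>t_0$, and choose $0<s_*<t_0-\tau$. For large $R$ the number $s=t_0-\tau_R$ lies in $[s_*,5L]$, and $x-\tau_Re_n\in\Omega_s$. By \eqref{geo}, the inequality $W_s(x-\tau_Re_n)>0$ becomes in the limit
$$v(x',x_n)\ge v(x',2t_0-x_n)\qquad\mbox{for }x_n>t_0>\tau.$$
The function $U(\bar x)$ also satisfies \eqref{U1} and \eqref{U2}. So the same inequality holds for $x_n<t_0<\tau$.

Since $v(0,x_n)\to+\infty$ as $x_n\to\pm\infty$, the function $v$ is not monotone in $x_n$. Hence $\tau$ is finite. Letting $t_0\to\tau$ from both sides shows that $v$ is symmetric about $\{x_n=\tau\}$. Moreover $\partial_nv\ge0$ for $x_n>\tau$. In that half-space $-\Delta\partial_nv=2e^{-2v}\partial_nv\ge0$ and $\partial_nv\not\equiv0$, so $\partial_nv>0$. A translation gives (ii).
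\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $k(u)<1/2$, then (iii) is impossible. In case (i) we use $m(r)\le CT(2r)$, which holds because $r^{n-2}m(r)$ increases. In case (ii), $v(r\,\cdot)/r\to|b\cdot x|$ with $b\neq0$. So the measures $re^{2u(rx)}dx$ converge weakly to $2|b|$ times the surface measure on $b^\perp$, and their masses in $B_1$ converge.

Let $n=2$. In both cases $|u|\le C(1+|x|)$, so $\int_{B_r}|\nabla u|^2=O(r^2)$ by Caccioppoli's inequality. Averaging the entire function $P=u_{zz}-u_z^2$ against radial bump functions of large radius shows that it is bounded, hence constant. Since $2P$ is the Schwarzian derivative of the developing map, that map is a linear-fractional function of $z$ or of $e^{\zeta z}$, $\zeta\ne0$. The elementary normalization in \cite[Section 3]{EGLX} gives \eqref{list}.
\end{proof}

\section{Further remarks}
For $n\ge3$, the conclusion of (ii) cannot be replaced by the planar list \eqref{list}. This follows from a standard bifurcation argument.

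\begin{proposition}\label{ex}
For every $n\ge3$ there are solutions of type (ii) which are bounded from above and are not constant in any direction.
\end{proposition}
\begin{proof}
Choose $\kappa_1,\dots,\kappa_{n-1}>0$ whose squares are linearly independent over $\mathbb Q$ and have sum $1$. We work with functions that are even in each variable and $2\pi/\kappa_i$-periodic in $x_i$ for $i<n$. For $0<\beta<\min\kappa_i$ let
$$Y=(\sech x_n)^\beta C^{0,1/2},\qquad Z=\R\oplus(\sech x_n)^\beta C^{2,1/2}.$$
Define $\mathcal F:\R\times Z\to Y$ by
$$\mathcal F(\mu,\varphi)=\mu\Delta_{x'}\varphi+\partial_n^2\varphi+(e^{2\varphi}-1)\sech^2x_n.$$

The operator $\Delta:Z\to Y$ has one-dimensional kernel and cokernel. So its compact perturbation $\mathcal L=\Delta+2\sech^2x_n$ is Fredholm of index zero. The only negative eigenvalue of $-\partial_n^2-2\sech^2x_n$ is $-1$, with eigenfunction $\sech x_n$. The even solution for the value $0$ is $1-x_n\tanh x_n$, which is unbounded. By the choice of the $\kappa_i$, the kernel of $\mathcal L$ is therefore spanned by
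$$\varphi_0=\sech x_n\prod_{i<n}\cos\kappa_ix_i.$$
The range of $\mathcal L$ is orthogonal to $\varphi_0$, so it does not contain $\Delta_{x'}\varphi_0=-\varphi_0$.

The Crandall--Rabinowitz theorem \cite{CR} gives zeros $(\mu_t,\varphi_t)$ of $\mathcal F$ with $\mu_t\to1$ and $\varphi_t=t\varphi_0+o(t)$ in $Z$. Then $u=\log\sech x_n+\varphi_t(\sqrt{\mu_t}\,x',x_n)$ solves \eqref{eq} and equals $-|x_n|+O(1)$. A direction in which $u$ is constant must be orthogonal to $e_n$. For small $t\ne0$ there is none, because $\partial_1\varphi_0,\dots,\partial_{n-1}\varphi_0$ are linearly independent.
\end{proof}

Two problems are not settled here. In case (iii), we do not know whether $2\rho$ must be an integer when $n\ge3$. In case (i), Theorem \ref{main} gives growth bounds but no symmetry. For this case we propose the following.

\begin{conjecture}
In every dimension, a solution of type (i) which is bounded from above and satisfies $\limsup_{r\to\infty}T(r)/\log r>1$ is invariant under the rotations about some affine subspace of codimension two.
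\end{conjecture}

\begin{thebibliography}{99}
\bibitem{BTWW} H. Berestycki, S. Terracini, K. Wang and J. Wei, On entire solutions of an elliptic system modeling phase separations, Adv. Math. 243 (2013), 102--126.

\bibitem{BEL} W. Bergweiler, A. Eremenko and J. Langley, On conformal metrics of constant positive curvature in the plane, arXiv:2208.04672.

\bibitem{CL} L. Caffarelli and F. Lin, Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries, J. Amer. Math. Soc. 21 (2008), 847--862.

\bibitem{CLZ} X. Cai, M. Lai and C. Zhang, An area growth estimate of the Liouville equation, arXiv:2409.19327.

\bibitem{CR} M. Crandall and P. Rabinowitz, Bifurcation from simple eigenvalues, J. Funct. Anal. 8 (1971), 321--340.

\bibitem{DF} E. Dancer and A. Farina, On the classification of solutions of $-\Delta u=e^u$ on $\R^N$: stability outside a compact set and applications, Proc. Amer. Math. Soc. 137 (2009), 1333--1338.

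\bibitem{EGLX} A. Eremenko, C. Gui, Q. Li and L. Xu, Rigidity results on Liouville equation, arXiv:2207.05587.

\bibitem{Farina} A. Farina, Stable solutions of $-\Delta u=e^u$ on $\R^N$, C. R. Math. Acad. Sci. Paris 345 (2007), 63--66.

\bibitem{GLWX} C. Gui, Q. Li, C. Wang and L. Xu, Concave entire solutions of the Liouville equation, arXiv:2610.33571.

\bibitem{LZ} Y. Y. Li and M. Zhu, Uniqueness theorems through the method of moving spheres, Duke Math. J. 80 (1995), 383--417.

\bibitem{NTTV} B. Noris, H. Tavares, S. Terracini and G. Verzini, Uniform H\"older bounds for nonlinear Schr\"odinger systems with strong competition, Comm. Pure Appl. Math. 63 (2010), 267--302.

\bibitem{OV} R. Ognibene and B. Velichkov, Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems, arXiv:2412.00781.

\bibitem{Savin} O. Savin, Regularity of flat level sets in phase transitions, Ann. of Math. (2) 169 (2009), 41--78.

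\bibitem{ST} N. Soave and S. Terracini, Liouville theorems and $1$-dimensional symmetry for solutions of an elliptic system modelling phase separation, Adv. Math. 279 (2015), 29--66.

\bibitem{TT} H. Tavares and S. Terracini, Regularity of the nodal set of segregated critical configurations under a weak reflection law, Calc. Var. Partial Differential Equations 45 (2012), 273--317.

\bibitem{Wang} K. Wang, Harmonic approximation and improvement of flatness in a singular perturbation problem, Manuscripta Math. 146 (2015), 281--298.
\end{thebibliography}
\end{document}
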